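\documentclass[reqno]{amsart}
\usepackage{amssymb,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Bis}{\mathrm{Bis}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\coAlg}{\mathrm{coAlg}}
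\newcommand{\Seq}{\mathrm{Seq}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Mack}{\mathrm{Mack}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\NN}{\mathbf N}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\ul}{\underline}
\newcommand{\bto}{\rightsquigarrow}
\newcommand{\Sus}{\Sigma^\infty_+}

\title{Norms, polynomial functors, and equivariant homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Goodwillie calculus on spectra is assembled from equivariant stable homotopy theory. For every finite group $G$, the symmetric monoidal $\infty$-category of $n$-excisive functors from genuine $G$-spectra to spectra is a limit of the $\infty$-categories of genuine $\Lambda$-spectra, formed along geometric fixed point functors, where $\Lambda$ runs through the finite groups acting on $G$-sets with at most $n$ orbits. This expresses every Taylor tower by a closed formula in Hill--Hopkins--Ravenel norms.

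Using this, we prove that norms recover unstable equivariant homotopy theory: $\Sus\Omega^\infty Y$ is the cofree normed coalgebra on any connected $G$-spectrum $Y$, and simply connected $G$-spaces are equivalent to simply connected normed coalgebras in genuine $G$-spectra. No finiteness hypothesis or completion is involved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Norms are what separates equivariant commutative algebra from ordinary higher algebra carried out in a category\footnote{All categories are $\infty$-categories unless stated otherwise.} of $G$-spectra. They were central to the solution of the Kervaire invariant problem \cite{HHR}, and Bachmann and Hoyois \cite{BH} organized them into a functor on spans of finite groupoids. Lenz, Linskens, and P\"utzst\"uck \cite{LLP} proved that the resulting normed algebras agree with strictly commutative ring spectra, both for a fixed finite group and globally. They also treated the \emph{multiplicative deflations} of Blumberg, Mandell, and Yuan \cite{BMY}, for which geometric fixed points serve as norms along surjections. We thus have good models for this structure, and the present paper asks how much it remembers.

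There are two classical hints that the answer reaches well beyond group actions. First, a reduced quadratic endofunctor of spectra is the same as a genuine $C_2$-spectrum $M$, the functor being $Y\mapsto(M\otimes\Nm_1^{C_2}Y)^{C_2}$. Second, the diagonal of a pointed space $X$ gives a genuine $C_2$-map $\Sigma^\infty X\to\Nm_1^{C_2}\Sigma^\infty X$ which is the identity on geometric fixed points, and in the metastable range such a map suffices to desuspend a spectrum \cite{Klein}. We will show that both statements extend to all degrees, and to $G$-spectra and $G$-spaces, once all finite groups are taken into account.

\subsection*{Bisets and norms}
Let $G$ and $\Lambda$ be finite groups. A \emph{biset} $S\colon G\bto\Lambda$ is a finite $G$-set with an action of $\Lambda$. The functor $X\mapsto\Hom_G(S,X)$ from $G$-sets to $\Lambda$-sets stabilizes to a symmetric monoidal functor
\[
S_\otimes\colon\Sp_G\to\Sp_\Lambda
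\]
of genuine equivariant spectra. Restrictions, inflations, norms, and geometric fixed points are all of this form. For $G=1$ we obtain the smash power $Y^{\otimes S}$ with its genuine $\Lambda$-action. If $S$ is transitive as a $G$-set, then $S_\otimes$ is a geometric fixed point functor followed by a restriction, and we call the biset \emph{transitive}.

\subsection*{Polynomial functors from equivariant data}
The layers of a Taylor tower are glued by Tate constructions \cite{Kuhn}, and so are the geometric fixed points of a genuine equivariant spectrum. This similarity has been studied intensively. Arone and Ching \cite{AC} classified Taylor towers by coalgebras over a comonad on symmetric sequences. Glasman \cite{Glasman} identified reduced $n$-excisive endofunctors of $\Sp$ with spectral Mackey functors on the category of surjections between non-empty sets with at most $n$ elements, and Barthel, Hilman, and Konovalov \cite{BHK} made this equivalence symmetric monoidal. For $n\ge3$ the category of surjections is not the orbit category of a group, so the relation to equivariant homotopy theory takes the form of a dictionary between two parallel theories \cite{ABHS,BHK}. Our first theorem constructs one theory from the other.

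Let $\Cc_n$ be the category of pairs $(\Lambda,S)$, where $S\colon G\bto\Lambda$ is a biset with at most $n$ orbits under $G$. A map $(\Lambda,S)\to(\Lambda',S')$ is a transitive biset $V\colon\Lambda\bto\Lambda'$ together with an isomorphism $S\times_\Lambda V\cong S'$.

\begin{introthm}[See Theorem~\ref{thm:poly}]\label{intro:poly}
For every finite group $G$ and every $n\ge0$ there is a symmetric monoidal equivalence
\[
\mathrm{Exc}^n(\Sp_G^\omega,\Sp)\simeq\lim_{(\Lambda,S)\in\Cc_n}\Sp_\Lambda
\]
between $n$-excisive functors under Day convolution and compatible families of genuine equivariant spectra. If $(\partial_SF)$ denotes the family associated to the $n$-excisive approximation $P_nF$ of a finitary functor $F\colon\Sp_G\to\Sp$, then
\[
P_nF(Y)\simeq\lim_{(\Lambda,S)\in\Cc_n}(\partial_SF\otimes S_\otimes Y)^\Lambda .
\]
\end{introthm}

Excision is meant in Goodwillie's sense \cite{Goo}, not in the equivariant sense of \cite{Dotto}. To our knowledge the theorem is new already for $G=1$. In that case it says that the derivatives of $F$ refine to genuine equivariant spectra, with $\Phi^H\partial_SF\simeq\partial_{S/H}F$, and that these identifications are all the data needed to rebuild the Taylor tower. The unit object corresponds to $\Sus\Omega^\infty$, so that
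\begin{equation}\tag{$*$}\label{eq:intro}
P_n(\Sus\Omega^\infty)(Y)\simeq\lim_{(\Lambda,S)\in\Cc_n}(Y^{\otimes S})^\Lambda .
\end{equation}

\subsection*{Normed coalgebras vs.\ $G$-spaces}
The right hand side of \eqref{eq:intro} resembles the formula for a cofree coalgebra. A \emph{normed $G$-coalgebra} is a genuine $G$-spectrum $C$ with a map $T_\otimes C\to S_\otimes C$ for every map $S\to T$ of bisets out of $G$, coherently compatible with composition of maps and of bisets. Formally, it is a natural transformation between two functors on the category of bisets (Definition~\ref{def:coalg}). This dualizes the description of normed algebras in \cite[\S2.3]{LLP}. The difference is that deflations are included and are required to undo inflations. The suspension spectrum of a $G$-space is an example.

\begin{introthm}[See Theorem~\ref{thm:cofree}]\label{intro:cofree}
For every $1$-connective genuine $G$-spectrum $Y$, the cofree normed $G$-coalgebra on $Y$ is $\Sus\Omega^\infty Y$.
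\end{introthm}

Call a $G$-space \emph{simply connected} or \emph{nilpotent} if all its fixed point spaces are, where nilpotent spaces are understood to be connected. Call a normed $G$-coalgebra \emph{simply connected} if the fiber of its counit $C\to\bS$ is $2$-connective.

\begin{introthm}[See Theorem~\ref{thm:recognition}]\label{intro:rec}
For every finite group $G$, the functor $\Sus$ is fully faithful from nilpotent $G$-spaces to normed $G$-coalgebras. It restricts to an equivalence between simply connected $G$-spaces and simply connected normed $G$-coalgebras.
\end{introthm}

Some hypothesis is unavoidable, since $\Sus$ cannot distinguish an acyclic space from a point. However, the theorem has a fiberwise form, which describes an arbitrary $G$-space by its equivariant fundamental groupoid and a coalgebra over it (Corollary~\ref{cor:relative}). Dually, it identifies simply connected finite complexes with certain ultra-commutative global ring spectra equipped with deflations (Corollary~\ref{cor:algebras} and Remark~\ref{rk:ucom}).

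For $G=1$, stable models of unstable homotopy types have a long history. The closest precursor of Theorem~\ref{intro:rec} is Heuts' equivalence between simply connected pointed spaces and simply connected \emph{Tate coalgebras} \cite{Heuts}. These are defined inductively: the $n$-th Tate diagonal is constructed only after the structure in lower arities has been chosen. Blomquist and Harper \cite{BlH} describe the same spaces as coalgebras over $\Sigma^\infty\Omega^\infty$, a comonad which is itself defined in terms of spaces. Theorem~\ref{intro:cofree} presents this comonad, and its equivariant analogue, by finite sets and norms.

A different line of work starts from Mandell's $p$-adic theorem \cite{Mandell}, whose finiteness hypotheses were removed by Bachmann and Burklund \cite{BB}. Following a program of Nikolaus \cite{NikICM}, Yuan \cite{Yuan} embedded simply connected finite complexes into $E_\infty$ rings with trivialized Frobenius; see \cite{Horel,Antieau} for integral models in finite type. The idea that norms and geometric fixed points govern the coherences of the Frobenius is Yuan's, and Nikolaus \cite{Nik} has recently used coalgebras in genuine spectra to construct a Frobenius action on coalgebras. Coalgebras for motivic norms appear in \cite{BHop}. Our arguments use no Frobenius action, no $p$-completion, and no form of the Segal conjecture, which is why they apply to all finite groups uniformly.

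\subsection*{Strategy and outline}
Section~\ref{sec:bisets} introduces bisets and their action on equivariant spectra. In Section~\ref{sec:gluing} we prove the technical result on which everything rests. A limit of categories $\Sp_\Lambda$ along geometric fixed point functors is indexed by an infinite category, but it admits a \emph{finite} isotropy separation whose strata are categories of free spectra. This follows the stratified view of equivariant spectra in \cite{GlasmanStrat,AMGR}. In Section~\ref{sec:poly} we match these strata with the layers of the Taylor tower and obtain Theorem~\ref{intro:poly}.

In Section~\ref{sec:cofree} we compute cofree coalgebras as Kan extensions, in the way free algebras are computed in \cite[\S3]{LLP}. The pointwise formula for this Kan extension turns out to be an equivariant form of \eqref{eq:intro}, which gives Theorem~\ref{intro:cofree}. Finally, Section~\ref{sec:recognition} deduces Theorem~\ref{intro:rec}. It uses an Eilenberg--Moore induction of the kind found in \cite{Mandell,BB}, followed by Carlsson's cosimplicial resolution \cite{Carlsson}.

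\section{Bisets and norms}\label{sec:bisets}

We write $\Map$ for mapping spaces and $\map$ for mapping spectra. Finite groups are regarded as groupoids with one object, and $\F_A$ denotes the $1$-category of functors from a finite groupoid $A$ to finite sets.

\subsection{The biset category}

\begin{definition}[cf.~\cite{Bouc}]
A \emph{biset} $U\colon A\bto B$ between finite groupoids is a functor $B^\op\to\F_A$, $b\mapsto U_b$. These form a $1$-category $\Bis(A,B)$. We call $U$ \emph{transitive} if each $U_b$ consists of exactly one $A$-orbit.
\end{definition}

A biset defines a functor $U_*\colon\F_A\to\F_B$ by $(U_*X)(b)=\Hom_A(U_b,X)$. Since $\F_B$ is freely generated by $B^\op$ under finite colimits, $U\mapsto U_*$ identifies $\Bis(A,B)^\op$ with the category of right adjoint functors $\F_A\to\F_B$. We use this to compose bisets, so that $(VU)_c=U\times_BV_c$. We write $\B$ for the $(2,1)$-category of finite groupoids, bisets, and their isomorphisms.

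Composition preserves disjoint unions in each variable, and $\B$ is semiadditive with biproduct $A\amalg B$. Transitive bisets are closed under composition. A finite $\Lambda$-set is a biset $\Lambda\bto1$, and $(\Lambda/H)U=U/H$. For a functor $f$ of finite groupoids, restriction $f^*$ and right Kan extension $f_*$ are maps in $\B$. Every $U_*$ is a composite $f_*g^*$, as one sees from the groupoid of elements of $U$.

\begin{construction}\label{con:Sp}
We follow \cite[\S8.2, \S8.5]{LLP}; see also \cite[\S9]{BH}. Let $P_\Sigma$ denote sifted cocompletion, and put $\Spc_A=P_\Sigma(\F_A)$ and $\Mack_A=P_\Sigma(\Span(\F_A))$. As each $U_*$ preserves finite limits, these are functors from $\B$ to symmetric monoidal categories with sifted colimits, and there is a natural map $\Spc_A\to\Mack_A$.

The stabilization $\Mack_A\to\Sp_A$ is the initial functor that inverts the suspension of the unit. This holds both among symmetric monoidal left adjoints and among symmetric monoidal functors preserving sifted colimits, and the functors $f^*$ and $f_*$ descend to the stabilizations (\emph{loc.\ cit.}). Hence so does every $U_*$. We obtain product preserving functors and a natural transformation
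\[
\ul\Spc,\ \ul\Sp\colon\B\to\Cat,\qquad\Sus\colon\ul\Spc\to\ul\Sp .
\]
We write $U_*$ and $U_\otimes$ for the effect of $U$ on spaces and on spectra, respectively.
\end{construction}

The functor $U_\otimes$ is symmetric monoidal and preserves sifted colimits, and $(U\amalg U')_\otimes=U_\otimes\otimes U'_\otimes$. If $U$ is transitive, then $U_*$ preserves finite coproducts, so $U_\otimes$ preserves all colimits. As it also preserves compact ($=$ dualizable) objects, its right adjoint $U^\flat$ preserves colimits.

For an orbit $O=\Gamma/H$ of a finite group $\Gamma$, the functor $O_\otimes\colon\Sp_\Gamma\to\Sp$ is the geometric fixed point functor, which we denote by $\phi^O$ or $\phi^H$. In particular, for $U\colon G\bto\Lambda$ and $H\le\Lambda$ we have
\begin{equation}\label{eq:phi}
\phi^HU_\otimes=(U/H)_\otimes=\bigotimes\nolimits_{O\subset U/H}\phi^O,
\end{equation}
where $O$ runs through the $G$-orbits of $U/H$.

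\subsection{Recollections on isotropy separation}
A $\Gamma$-spectrum $M$ is \emph{concentrated at $O$} if $\phi^{O'}M=0$ for all orbits $O'\not\cong O$. It is \emph{free} if it is concentrated at $\Gamma/1$. We use the following standard facts; see \cite{LMS,AMGR}.
\begin{enumerate}
\item[(E1)] The functors $\phi^O$ are jointly conservative. A $\Gamma$-spectrum is $k$-connective, meaning that all its genuine fixed points are, if and only if all $\phi^OM$ are $k$-connective.
\item[(E2)] Every $M$ has a finite filtration whose subquotients are concentrated at single orbits $O$ with $\phi^OM\ne0$.
\item[(E3)] The free $\Gamma$-spectra form the localizing subcategory generated by the coinduction of $\bS$ from the trivial group. For free $M$ there is a natural equivalence $M^\Gamma\simeq M_{h\Gamma}$.
\item[(E4)] Let $R_O$ be the value at $\bS$ of the right adjoint of $\phi^O$. For $O=\Gamma/H$ it is induced from the $H$-spectrum $\Sigma^\infty\widetilde E\mathcal P$, where $\mathcal P$ is the family of proper subgroups. Consequently, the translates of the counit $\phi^OR_O\to\bS$ give an equivalence $\phi^{O'}R_O\simeq\prod_{\Iso(O,O')}\bS$.
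\end{enumerate}

Let $U\colon\Gamma\bto\Lambda$ be a transitive biset between groups. Write $O$ for its underlying $\Gamma$-set, $\rho\colon\Lambda\to\Aut(O)$ for the action, and $\Lambda_0=\ker\rho$. The restriction of $U_\otimes$ to $\Lambda_0$ is the inflation of $\phi^O$. The counit of $U_\otimes\dashv U^\flat$ therefore induces a natural map $c\colon\phi^OU^\flat M\to M^{\Lambda_0}$.

\begin{lemma}\label{lem:free}
In this situation, the following hold.
\begin{enumerate}
\item If $M$ is a free $\Lambda$-spectrum, then $U^\flat M$ is concentrated at $O$. Moreover, if $w$ runs through representatives for the cosets of $\rho(\Lambda)$ in $\Aut(O)$, then the maps $c\circ w$ define an equivalence $\phi^OU^\flat M\simeq\prod_wM^{\Lambda_0}$.
\item If $\rho$ is an isomorphism, then $M'\to U^\flat U_\otimes M'$ is an equivalence for every $\Gamma$-spectrum $M'$ concentrated at $O$.
\end{enumerate}
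In particular, the spectra $R_O$ generate $\Sp_\Gamma$ as a localizing subcategory.
\end{lemma}

\begin{proof}
All functors in (1) preserve colimits, so by (E3) we may take $M$ to be coinduced from $\bS$. Then $U^\flat M=R_O$ and $M^{\Lambda_0}=\prod_{\rho(\Lambda)}\bS$. Under (E4), the map $c$ is the projection $\prod_{\Aut(O)}\bS\to\prod_{\rho(\Lambda)}\bS$. This proves (1).

In (2), the spectrum $U_\otimes M'$ is free by \eqref{eq:phi}. By (1), both sides of the unit are concentrated at $O$, and $\phi^O$ of the unit is a section of the equivalence $c$. The last statement follows from (2), (E2), and (E3).
\end{proof}

\section{Gluing along geometric fixed points}\label{sec:gluing}

Let $\T\subset\B$ be the subcategory of finite groups and transitive bisets, and let $\Jj\to\T$ be a left fibration. For $x\in\Jj$ we write $\Lambda_x$ for its image in $\T$, and $Vx$ for its pushforward along a transitive biset $V$. Let $\Zz$ be the fiber over the trivial group. For $H\le\Lambda_x$ put $x/H=(\Lambda_x/H)x\in\Zz$. The group $\Lambda_x$ acts on the \emph{underlying object} $x/1$.

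\begin{definition}\label{def:adm}
We call $\Jj$ \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item $\Zz$ is a finite groupoid, and for every $\Lambda$ the functor $x\mapsto x/1$ identifies the fiber over $\Lambda$ with the groupoid of objects of $\Zz$ with a $\Lambda$-action. We write $\tilde z$ for $z\in\Zz$ with its tautological action of $\Aut(z)$.
\item There is a function $\pi_0\Zz\to\mathbb N$, called \emph{size}, with the following property. For $H'\le H\le\Aut(z)$, either $\tilde z/H\cong\tilde z/H'$ or $\tilde z/H$ has smaller size than $\tilde z/H'$. The latter holds whenever $H'=1\ne H$.
\end{enumerate}
\end{definition}

By (1), any $x$ with underlying object $z$ is the restriction of $\tilde z$ along a homomorphism $\alpha\colon\Lambda_x\to\Aut(z)$, and then $x/H\cong\tilde z/\alpha(H)$.

\begin{example}\label{ex:Tplus}
Let $\T^+_{\Lambda/}\subset\T_{\Lambda/}$ be the full subcategory of bisets whose underlying $\Lambda$-set is not free. It is admissible: $\Zz$ is the groupoid of non-free $\Lambda$-orbits, and size is cardinality. All automorphism groups in $\Zz$ have order less than $|\Lambda|$.
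\end{example}

For admissible $\Jj$ we define
\[
\Sp(\Jj)=\lim_{x\in\Jj}\Sp_{\Lambda_x}.
\]
This is a presentably symmetric monoidal stable category, with pointwise colimits and tensor products, and $\map(W,M)=\lim_x\map(W_x,M_x)$. Since $\phi^HM_x=M_{x/H}$, the functors $M\mapsto M_z$ for $z\in\Zz$ are jointly conservative. The \emph{support} of $M$ is the set of those $z\in\pi_0\Zz$ with $M_z\ne0$.

\begin{proposition}\label{prop:strata}
Let $\Jj$ be admissible.
\begin{enumerate}
\item The unit of $\Sp(\Jj)$ has a finite filtration with subquotients $E_z$ for $z\in\pi_0\Zz$, where $E_z$ is supported at $z$ and $(E_z)_z=\bS$. Thus every $M$ has a natural finite filtration with subquotients $E_z\otimes M$.
\item Let $M$ be supported on a set $Z\subset\pi_0\Zz$ whose elements all have the same size. Then $M_{\tilde z}$ is free for $z\in Z$, and for every $W$ the map
\[
\map(W,M)\to\prod\nolimits_{z\in Z}\map(W_{\tilde z},M_{\tilde z})
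\]
is an equivalence.
\end{enumerate}
\end{proposition}

For the proof, enumerate $\pi_0\Zz$ as $z_1,\dots,z_r$ in order of non-decreasing size. Let $\Jj_k\subset\Jj$ be the full subcategory of those $x$ whose underlying object is among $z_1,\dots,z_k$. By Definition~\ref{def:adm}(2), every map out of an object of $\Jj_k$ stays in $\Jj_k$.

\begin{lemma}\label{lem:cell}
Let $\Lambda=\Aut(z_k)$. For every functor $F\colon\Jj_k\to\Sp$ the following square is a pullback:
\[
\begin{tikzcd}
\lim_{\Jj_k}F\arrow[r]\arrow[d] & F(\tilde z_k)\arrow[d]\\
\lim_{\Jj_{k-1}}F\arrow[r] & \lim_{V\in\T^+_{\Lambda/}}F(V\tilde z_k).
\end{tikzcd}
\]
\end{lemma}

\begin{proof}
We have $\Jj_{\tilde z_k/}\simeq\T_{\Lambda/}$, and $V\tilde z_k$ lies in $\Jj_{k-1}$ if and only if $V$ is not free. Free transitive bisets $\Lambda\bto\Lambda'$ are the same as functors of groupoids $\Lambda'\to\Lambda$. So if $y\in\Jj_k$ does not lie in $\Jj_{k-1}$, then $h(y)=\Map(\tilde z_k,y)$ is contractible by Definition~\ref{def:adm}(1).

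Let $e\colon\Jj_k\to\Spc$ be the functor that is a point on $\Jj_{k-1}$ and empty elsewhere. By the above, the pushout of $e\leftarrow e\times h\to h$ is the terminal functor. Taking the limits of $F$ weighted by these four functors gives the square.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strata}]
For $x\in\Jj$, the subgroups $H\le\Lambda_x$ with $x/H\notin\{z_1,\dots,z_k\}$ form a family, by Definition~\ref{def:adm}(2). Let $E^k_x$ be its universal space, a subterminal object of $\Spc_{\Lambda_x}$. Comparing fixed points shows $V_*E^k_x=E^k_{Vx}$. We therefore obtain subterminal objects $\emptyset=E^r\to\dots\to E^0=*$ of $\lim_x\Spc_{\Lambda_x}$. Taking $E_{z_k}$ to be the cofiber of $\Sus E^k\to\Sus E^{k-1}$ proves (1).

In (2), freeness holds because $\tilde z/H$ has smaller size than $z$ for $H\ne1$. For the same reason, if $M$ is supported at one element of $Z$, then $M_{\tilde z}=0$ for all other $z\in Z$. By (1) we may thus assume $Z=\{z_j\}$.

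We argue by induction on the largest order of an automorphism group in $\Zz$, and apply Lemma~\ref{lem:cell} to $F(x)=\map(W_x,M_x)$. As $M$ vanishes on $\Jj_{j-1}$, the lemma gives $\lim_{\Jj_j}F\simeq F(\tilde z_j)$. It remains to show that the right hand vertical map in the lemma is an equivalence for $k>j$. For such $k$, the $\Lambda$-spectrum $M_{\tilde z_k}$ has trivial underlying spectrum. So it suffices to show that
\begin{equation}\label{eq:descent}
\map(W',M')\to\lim_{V\in\T^+_{\Lambda/}}\map(V_\otimes W',V_\otimes M')
\end{equation}
is an equivalence for all $W',M'\in\Sp_\Lambda$ with $\phi^1M'=0$.

By (E2) we may assume that $M'$ is concentrated at a non-free orbit $O$. Then $(V_\otimes M')_V\in\Sp(\T^+_{\Lambda/})$ is supported at $O$. By Example~\ref{ex:Tplus} the induction hypothesis applies, and it identifies the target of \eqref{eq:descent} with $\map(\tilde O_\otimes W',\tilde O_\otimes M')$. Now Lemma~\ref{lem:free}(2) shows that \eqref{eq:descent} is an equivalence.
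\end{proof}

\section{Polynomial functors as families of equivariant spectra}\label{sec:poly}

For the rest of the paper we fix a finite group $G$. We write $\ell(S)$ for the number of $G$-orbits of $S$.

\begin{construction}
Let $\Cc_n\to\T$ be the left fibration whose fiber over $\Lambda$ is the groupoid of bisets $S\colon G\bto\Lambda$ with $\ell(S)\le n$. It is admissible, with size given by cardinality. We call $\Seq_n=\Sp(\Cc_n)$ the category of \emph{genuine symmetric sequences}. The norms assemble into a symmetric monoidal functor
\[
\NN\colon\Sp_G\to\Seq_n,\qquad Y\mapsto(S_\otimes Y)_S .
\]

We identify $\Fun(\Sp_G^\omega,\Sp)$ with the category of finitary functors $\Sp_G\to\Sp$. It is generated under colimits and shifts by the functors $r_X=\Sus\Map(X,-)$ for compact $X$. By the universal property of Day convolution \cite[\S4.8.1]{HA}, the symmetric monoidal functor $X\mapsto(\NN X)^\vee$ extends to a symmetric monoidal left adjoint
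\[
\partial\colon\Fun(\Sp_G^\omega,\Sp)\to\Seq_n,\qquad\partial r_X=(\NN X)^\vee .
\]
Its right adjoint $\Psi$ is given on compact $Y$ by
\begin{equation}\label{eq:Psi}
\Psi(M)(Y)=\map(\mathbf 1,M\otimes\NN Y)=\lim_{(\Lambda,S)\in\Cc_n}(M_S\otimes S_\otimes Y)^\Lambda .
\end{equation}
\end{construction}

\begin{theorem}\label{thm:poly}
The functor $\Psi$ is fully faithful, and its essential image consists of the $n$-excisive functors. Formula \eqref{eq:Psi} holds for all $Y\in\Sp_G$, and the unit $F\to\Psi\partial F$ exhibits its target as $P_nF$.
\end{theorem}

As $\partial$ is symmetric monoidal, this implies Theorem~\ref{intro:poly}. The proof will compare derivatives, so we first fix a convenient form of these.

\subsection{Derivatives at finite $G$-sets}
Let $S=O_1\amalg\dots\amalg O_\ell$ be a finite $G$-set, decomposed into orbits. For a finitary functor $F$ we define
\[
\delta_SF=(P_{1,\dots,1}\mathrm{cr}_\ell F)(R_{O_1},\dots,R_{O_\ell}),
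\]
the value of the multilinearized $\ell$-th cross effect, with $\delta_\emptyset F=F(0)$. For $G=1$ this is the $\ell$-th Goodwillie derivative.

By \cite{Goo} and \cite[\S6.1]{HA}, the functor $\delta_S$ preserves colimits, inverts $F\to P_nF$ for $n\ge\ell$, and vanishes on $m$-homogeneous functors for $m\ne\ell$. Moreover, the $\delta_S$ with $\ell(S)\le n$ are jointly conservative on finitary $n$-excisive functors. Indeed, the $n$-th cross effect of such a functor preserves colimits in each variable. If it vanishes on the generators $R_O$ of Lemma~\ref{lem:free}, then it is zero and the functor is $(n-1)$-excisive, so we can induct.

By \eqref{eq:phi}, the functor $S_\otimes\colon\Sp_G\to\Sp$ is $\ell$-homogeneous. The projection
\[
S_\otimes(Y_1\oplus\dots\oplus Y_\ell)\to\phi^{O_1}Y_1\otimes\dots\otimes\phi^{O_\ell}Y_\ell
\]
and the counits $\phi^{O_i}R_{O_i}\to\bS$ define a map $e\colon\delta_S(S_\otimes)\to\bS$. For any finite $G$-set $S'$, the translates of $e$ give an equivalence
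\begin{equation}\label{eq:dS}
\delta_S(S'_\otimes)\simeq\prod\nolimits_{\Iso_G(S,S')}\bS .
\end{equation}
To see this, note that both sides vanish unless $S'$ has $\ell$ orbits $O'_1,\dots,O'_\ell$. In that case the left hand side is $\bigoplus_{\sigma\in\Sigma_\ell}\bigotimes_i\phi^{O'_{\sigma(i)}}R_{O_i}$, and (E4) applies.

\begin{lemma}\label{lem:Psi}
For $M\in\Seq_n$, the right hand side of \eqref{eq:Psi} is a finitary $n$-excisive functor of $Y\in\Sp_G$, and it preserves colimits in $M$. If $S$ is a $G$-set with $\ell(S)\le n$, then projecting to the object $(1,S)$ of $\Cc_n$ yields an equivalence
\[
\theta_S\colon\delta_S\Psi(M)\to M_S\otimes\delta_S(S_\otimes)\xrightarrow{\;1\otimes e\;}M_S .
\]
In particular, $\Psi$ is conservative.
\end{lemma}

\begin{proof}
If $M$ is supported at a single $G$-set $S'$, then Proposition~\ref{prop:strata}(2) and (E3) give
\begin{equation}\label{eq:layer}
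\map(\mathbf 1,M\otimes\NN Y)\simeq(M_{\tilde S'}\otimes\tilde S'_\otimes Y)^{\Aut(S')}\simeq(M_{S'}\otimes S'_\otimes Y)_{h\Aut(S')} .
\end{equation}
This is finitary and $\ell(S')$-homogeneous in $Y$, and it preserves colimits in $M$. The first statement now follows from Proposition~\ref{prop:strata}(1), which also reduces the second to $M$ as in \eqref{eq:layer}.

If $S'\not\cong S$, then the source of $\theta_S$ vanishes by \eqref{eq:dS}, and so does the target. Let $S'=S$ and $\Lambda=\Aut(S)$. Genuine fixed points preserve colimits, so $\delta_S\Psi(M)$ is the spectrum of $\Lambda$-fixed points of $M_{\tilde S}\otimes\delta_S(\tilde S_\otimes)$. The map $1\otimes e$ is adjoint to a map from this $\Lambda$-spectrum to the coinduction of $M_S$. Both are free, and the map is an underlying equivalence by \eqref{eq:dS}. It is therefore an equivalence, and on fixed points it induces $\theta_S$.
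\end{proof}

\subsection{The comparison}
For compact $X$, the unit of $\partial\dashv\Psi$ at $r_X$ is the map
\[
\alpha_X\colon\Sus\Map(X,Y)\to\map(\NN X,\NN Y)
\]
given by applying $\NN$ to morphisms.

\begin{lemma}\label{lem:alpha}
The map $\delta_S\alpha_X$ is an equivalence whenever $\ell(S)\le n$.
\end{lemma}

\begin{proof}
We have $r_X(Y_1\oplus\dots\oplus Y_\ell)=\bigotimes_ir_X(Y_i)$, and the linearization of the reduced part of $r_X$ is the counit $r_X\to\map(X,-)$. Hence $\delta_Sr_X=\bigotimes_i\map(X,R_{O_i})$. The composite $\theta_S\circ\delta_S\alpha_X$ is obtained by multilinearizing the map
\[
\bigotimes\nolimits_i\Sus\Map(X,Y_i)\to\map\Big(\bigotimes\nolimits_i\phi^{O_i}X,\bigotimes\nolimits_i\phi^{O_i}Y_i\Big),\qquad(g_i)\mapsto\bigotimes\nolimits_i\phi^{O_i}(g_i),
\]
setting $Y_i=R_{O_i}$, and composing with the counits. It is thus the tensor product of the adjunction equivalences $\map(X,R_{O_i})\simeq(\phi^{O_i}X)^\vee$. We conclude by Lemma~\ref{lem:Psi}.
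\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
By Lemma~\ref{lem:Psi}, formula \eqref{eq:Psi} holds for all $Y$, and $\Psi$ preserves colimits and takes values in $n$-excisive functors. By Lemma~\ref{lem:alpha}, the functors $\delta_S$ with $\ell(S)\le n$ invert the unit $F\to\Psi\partial F$ for the generators $F=r_X$, hence for all $F$. Joint conservativity shows that $P_nF\to\Psi\partial F$ is an equivalence.

In particular, the unit is invertible at every $n$-excisive functor. By the triangle identity, $\Psi$ inverts the counit. As $\Psi$ is conservative, the counit is an equivalence.
\end{proof}

\begin{example}
For $G=1$, the category $\Cc_2$ is the disjoint union of $\T_{1/}$, corresponding to the empty set, and $\T_{C_2/}$. Thus $\Seq_2=\Sp\times\Sp_{C_2}$, and we recover the description of quadratic functors from the introduction.
\end{example}

\begin{corollary}\label{cor:conv}
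If $X$ is compact and $\map(X,Y)$ is $1$-connective, then the fiber of $\alpha_X\colon\Sus\Map(X,Y)\to\map_{\Seq_n}(\NN X,\NN Y)$ is $(n+1)$-connective.
\end{corollary}

\begin{proof}
Put $E=\map(X,Y)$. Since $\map(X,-)$ is exact, the theorem identifies $\alpha_X$ with $\Sus\Omega^\infty E\to P_n(\Sus\Omega^\infty)(E)$. The Taylor tower of $\Sus\Omega^\infty\colon\Sp\to\Sp$ converges on $1$-connective spectra, and its $k$-th layer is the $k$-connective spectrum $(E^{\otimes k})_{h\Sigma_k}$; see \cite{AK}.
\end{proof}

\section{Cofree normed coalgebras}\label{sec:cofree}

\subsection{Normed coalgebras}
For functors $\Aa,\Dd\colon\B\to\Cat$ we write $\Nat(\Aa,\Dd)$ for the category of natural transformations.

\begin{definition}\label{def:coalg}
The category of \emph{normed $A$-coalgebras} is
\[
\coAlg(A)=\Nat\big(\Bis(A,-)^\op,\ul\Sp\big).
\]
Precomposition makes it into a functor of $A\in\B$.
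\end{definition}

The groupoid core of $\Bis(A,-)^\op$ is the functor corepresented by $A$. Restricting to it gives a forgetful functor $\coAlg(A)\to\Sp_A$, natural in $A$, which we suppress from the notation. The value of a coalgebra $C$ at a biset $T$ is $T_\otimes C$, so the forgetful functor is conservative. The map from the empty biset to the identity biset gives a counit $C\to\bS$.

\begin{construction}
Recall that $\Bis(A,B)^\op$ is the category of right adjoint functors $\F_A\to\F_B$. Evaluation thus defines a functor $\F_A\to\Nat(\Bis(A,-)^\op,\ul\Spc)$, natural in $A\in\B$. The target has pointwise sifted colimits, so this functor extends naturally to $\Spc_A$. Composing with $\Sus$, we obtain a natural lift
\[
\Sus\colon\Spc_A\to\coAlg(A).
\]
The structure map of $\Sus X$ associated to $f\colon S\to T$ is induced by $f^*\colon T_*X\to S_*X$.
\end{construction}

\begin{lemma}\label{lem:limits}
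A cone in $\coAlg(G)$ is a limit cone if $T_\otimes$ takes it to a limit cone for every biset $T\colon G\bto\Lambda$. This applies in particular
\begin{enumerate}
\item to coaugmented cosimplicial objects that are split on underlying $G$-spectra;
\item to cones $C\to C_m$ over towers of connective coalgebras, where $C$ is connective and the connectivity of $C\to C_m$ tends to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $\Nat(\Aa,\Dd)$ is the limit of the categories $\Fun(\Aa(B),\Dd(B'))$, indexed by the twisted arrows $B\bto B'$ of $\B$. By assumption each projection takes the cone to a pointwise limit cone, which proves the first claim. Case (1) holds because split totalizations are preserved by every functor. In case (2), the connectivity of $T_\otimes C\to T_\otimes C_m$ tends to infinity by \eqref{eq:phi} and (E1).
\end{proof}

\begin{lemma}\label{lem:products}
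The category $\coAlg(G)$ has finite products, and $\Sus\colon\Spc_G\to\coAlg(G)$ preserves them.
\end{lemma}

\begin{proof}
Let $\Aa=\Bis(G,-)^\op$. As $\B$ is semiadditive, so is the category of product preserving functors $\B\to\Cat$ \cite[\S2]{GGN}. For any such functor $\Dd$ we get $\Nat(\Aa\times\Aa,\Dd)\simeq\Nat(\Aa,\Dd)^2$; on the level of morphisms this follows by also considering $\Fun([k],\Dd)$.

Disjoint union defines a natural transformation $\mu\colon\Aa\times\Aa\to\Aa$. It is right adjoint to the diagonal $\Delta$ in the $2$-category $\Fun(\B,\Cat)$, because composition of bisets preserves disjoint unions. Hence $\mu^*\dashv\Delta^*$. Under the above equivalence $\mu^*$ is the diagonal of $\Nat(\Aa,\Dd)$, so $\Delta^*$ computes binary products. The empty biset provides a terminal object in the same way.

These adjunctions are given by precomposition, so they commute with postcomposition by $\Sus\colon\ul\Spc\to\ul\Sp$. Finally, $\Spc_G\to\Nat(\Aa,\ul\Spc)$ preserves finite products, since each $T_*$ does.
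\end{proof}

We can now state the main result of this section.

\begin{theorem}\label{thm:cofree}
Let $Y$ be a $1$-connective $G$-spectrum. For every $C\in\coAlg(G)$, composition with the counit $\epsilon\colon\Sus\Omega^\infty Y\to Y$ is an equivalence
\[
\Map_{\coAlg(G)}(C,\Sus\Omega^\infty Y)\xrightarrow{\;\sim\;}\Map_{\Sp_G}(C,Y).
\]
\end{theorem}

The proof occupies the remainder of the section. We abbreviate $D=\Sus\Omega^\infty Y$.

\subsection{Reduction to a limit formula}
For a biset $T\colon G\bto B$, let $\Kk(T)$ be the category of triples $(U,S,f)$ consisting of bisets $U\colon B\bto B'$ and $S\colon G\bto B'$ and a map $f\colon S\to UT$. Its morphisms are given by postcomposition with bisets, so it is a left fibration over $\B$. For $W\in\Sp_B$, the composites
\begin{equation}\label{eq:cone}
U_\otimes T_\otimes D\xrightarrow{\;f^*\;}S_\otimes D\xrightarrow{\;S_\otimes\epsilon\;}S_\otimes Y
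\end{equation}
define a map
\begin{equation}\label{eq:kan}
\Map(W,T_\otimes D)\to\lim_{(U,S,f)\in\Kk(T)}\Map(U_\otimes W,S_\otimes Y).
\end{equation}

\begin{lemma}\label{lem:kan}
If \eqref{eq:kan} is an equivalence for all $T$ and $W$, then Theorem~\ref{thm:cofree} holds.
\end{lemma}

\begin{proof}
Let $p\colon\mathcal X\to\B$ and $q\colon\mathcal E\to\B$ be the cocartesian unstraightenings of $\Bis(G,-)^\op$ and $\ul\Sp$. Let $i\colon\mathcal X_0\to\mathcal X$ be the inclusion of the unstraightening of the groupoid core. Then $\coAlg(G)$ and $\Sp_G$ are full subcategories of $\Fun_{/\B}(\mathcal X,\mathcal E)$ and $\Fun_{/\B}(\mathcal X_0,\mathcal E)$, and the forgetful functor is restriction along $i$.

For $a=(B,T)\in\mathcal X$, the comma category $a\downarrow i$ is $\Kk(T)$. For $W\in\mathcal E$, consider the square
\[
\begin{tikzcd}
\Map_{\mathcal E}(W,Da)\arrow[r]\arrow[d] & \lim_{a\to ia_0}\Map_{\mathcal E}(W,Ya_0)\arrow[d]\\
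\Map_\B(qW,pa)\arrow[r] & \lim_{a\to ia_0}\Map_\B(qW,pia_0).
\end{tikzcd}
\]
On vertical fibers over $V\colon qW\bto B$ it induces the map \eqref{eq:kan} for $V_\otimes W$. It is therefore a pullback.

Put $W=Ca$ and take the end over $a$. The limits on the right are the pointwise formul\ae\ for right Kan extension along $i$, formed in presheaves on $\mathcal E$ and on $\B$. The resulting pullback square thus has rows
\[
\Map_{\Fun(\mathcal X,\mathcal E)}(C,D)\to\Map_{\Fun(\mathcal X_0,\mathcal E)}(Ci,Y)
\quad\text{and}\quad
\Map(p,p)\to\Map(pi,pi).
\]
Passing to fibers over the identity of $p$ gives the claim.
\end{proof}

If $B=\Gamma$ is a group, let $\Jj(T)\subset\Kk(T)$ be the full subcategory of those triples for which $B'$ is a group and $U$ is transitive.

\begin{lemma}\label{lem:reduce}
The limit in \eqref{eq:kan} is the product, over the components $\Gamma$ of $B$, of the corresponding limits over $\Jj(T|_\Gamma)$. Moreover, $\Jj(T)$ is a left fibration over $\T$.
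\end{lemma}

\begin{proof}
Let $\Kk^t\subset\Kk(T)$ be the full subcategory where $U$ is transitive. Given $x=(U,S,f)\in\Kk(T)$, let $m\colon B''\to B'$ be the finite covering whose fiber over $b'$ is the set of orbits of $U_{b'}$. Composing a biset with $m_*\colon B''\bto B'$ takes disjoint unions over the fibers of $m$. Decomposing $U$ into orbits and $S$ along $f$ therefore gives an object $x'\in\Kk^t$ and a map $x'\to x$ lying over $m_*$.

Let $V\colon y\to x$ be a map out of some $y=(U_0,S_0,f_0)\in\Kk^t$. As $U_0$ is transitive, the orbits of $V_{b'}$ correspond bijectively to the orbits of $(VU_0)_{b'}\cong U_{b'}$. So $V$ factors through $x'\to x$ in an essentially unique way. Hence the inclusion of $\Kk^t$ has a right adjoint, and we may form the limit over $\Kk^t$.

The same count of orbits shows that all maps in $\Kk^t$ are given by transitive bisets. A map from $x\in\Kk^t$ to an object over a connected groupoid thus factors uniquely through exactly one of the restrictions $x_j$ of $x$ to the components of $B'$. Our diagram takes $x$ to the product of its values at the $x_j$. It is therefore right Kan extended from the objects over connected groupoids, and these form the disjoint union of the categories $\Jj(T|_\Gamma)$.
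\end{proof}

\subsection{Computing the limit}
Fix $T\colon G\bto\Gamma$, and let $\Jj_n(T)\subset\Jj(T)$ be the full subcategory where $\ell(S)\le n$. Its fiber over the trivial group consists of triples $z=(O,S,f)$, where $O$ is a $\Gamma$-orbit, $S$ is a $G$-set, and $f\colon S\to OT$ is a $G$-map. Its fiber over $\Lambda$ consists of such triples with a $\Lambda$-action. An automorphism of $z$ is determined by its effect on $O\amalg S$, so $\Jj_n(T)$ is admissible with size $|O|+|S|$.

Let $p\colon\Jj_n(T)\to\Cc_n$ be the functor that only remembers $S$. Let $u\colon\Sp_\Gamma\to\Sp(\Jj_n(T))$ be the colimit preserving functor $W\mapsto(U_\otimes W)$, with right adjoint $u^\flat$. The maps \eqref{eq:cone} are adjoint to a map of $\Gamma$-spectra
\[
\beta_n\colon T_\otimes D\to u^\flat p^*\NN Y .
\]

\begin{proposition}\label{prop:beta}
Let $O$ be a $\Gamma$-orbit and $X=\Sus OT\in\Sp_G$. Then $\phi^O\beta_n$ is equivalent to the map $\alpha_X\colon\Sus\Map(X,Y)\to\map_{\Seq_n}(\NN X,\NN Y)$.
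\end{proposition}

\begin{proof}
Put $\Jj'=\Jj_n(OT)$, where $OT$ is regarded as a biset $G\bto1$. Its objects are pairs of a biset $S\colon G\bto\Lambda$ and a $\Lambda$-invariant $G$-map $f\colon S\to OT$. Equipping $O$ with the trivial $\Lambda$-action defines a functor $j\colon\Jj'\to\Jj_n(T)$ over $\T$. We will compare both targets with a limit over $\Jj'$.

First, $j^*uW$ is the family of inflations of $\phi^OW$. For $M\in\Sp(\Jj_n(T))$, the counit of $u\dashv u^\flat$ therefore gives a map
\[
a\colon\phi^Ou^\flat M\to\map_{\Sp(\Jj')}(\mathbf 1,j^*M).
\]
We claim that $a$ is an equivalence. By Proposition~\ref{prop:strata}(1) we may assume that $M$ is supported at a single triple $z$. Let $U\colon\Gamma\bto\Aut(z)$ be the first entry of $\tilde z$, with $\rho$ and $\Lambda_0$ as in Lemma~\ref{lem:free}. By Proposition~\ref{prop:strata}(2), $M_{\tilde z}$ is free and $u^\flat M=U^\flat M_{\tilde z}$.

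If the orbit underlying $U$ is not isomorphic to $O$, then both sides of $a$ vanish. Otherwise we may assume $z=(O,S,f)$. Then $j^*M$ is supported on the translates of $(S,f)$ under $\Aut(O)$. Their isomorphism classes are indexed by the cosets of $\rho(\Aut(z))$ in $\Aut(O)$. They all have the same size, and their automorphism group is $\Lambda_0$. By Proposition~\ref{prop:strata}(2), the target of $a$ is $\prod_w(M_{\tilde z})^{\Lambda_0}$. The components of $a$ are the maps $c\circ w$, so the claim follows from Lemma~\ref{lem:free}(1).

Second, an object $(S,f)$ of $\Jj'$ determines a fixed point $f$ of the finite $\Lambda$-set $\Hom_G(S,OT)$, whose suspension spectrum is $S_\otimes X$. These fixed points define a map $\mathbf 1\to j^*p^*\NN X$. For $M\in\Seq_n$ we obtain a map
\[
b\colon\map_{\Seq_n}(\NN X,M)\to\map_{\Sp(\Jj')}(\mathbf 1,j^*p^*M).
\]
This too is an equivalence. As before we may assume that $M$ is supported at a single $G$-set $S$. Then Proposition~\ref{prop:strata}(2) identifies $b$ with the equivalence
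\[
\map_{\Sp_{\Aut(S)}}\big(\Sus\Hom_G(S,OT),M_{\tilde S}\big)\simeq\prod\nolimits_{[f]}(M_{\tilde S})^{\Aut(S)_f},
\]
where $[f]$ runs through the $\Aut(S)$-orbits of $\Hom_G(S,OT)$.

Finally, $\phi^OT_\otimes D=\Sus\Map_G(OT,\Omega^\infty Y)=\Sus\Map(X,Y)$, and we claim that $a\circ\phi^O\beta_n\simeq b\circ\alpha_X$. Both maps are determined by their adjoints, which are maps of spaces out of $\Map(X,Y)$. Let $g\colon OT\to\Omega^\infty Y$ be a point, with adjoint $\hat g=\epsilon\circ\Sus g$. The second composite takes $g$ to the family
\[
\bS\xrightarrow{\;f\;}S_\otimes X\xrightarrow{\;S_\otimes\hat g\;}S_\otimes Y,\qquad(S,f)\in\Jj'.
\]
The first takes it to the family of composites of $S_\otimes\epsilon$ with the fixed point $f^*g=S_*(g)\circ f$ of $S_*\Omega^\infty Y$. Since $\Sus S_*(g)=S_\otimes\Sus g$, these families agree, naturally in $g$ and in $(S,f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cofree}]
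By Lemmas~\ref{lem:kan} and~\ref{lem:reduce}, we must show that \eqref{eq:kan} is an equivalence for $B=\Gamma$ a group and with $\Kk(T)$ replaced by $\Jj(T)=\bigcup_n\Jj_n(T)$. This says that the maps $\beta_n$ exhibit $T_\otimes D$ as the limit of their targets.

For each $\Gamma$-orbit $O$, the spectrum $\map(\Sus OT,Y)$ is a finite sum of fixed point spectra of $Y$, hence $1$-connective. By Proposition~\ref{prop:beta}, Corollary~\ref{cor:conv}, and (E1), the fiber of $\beta_n$ is an $(n+1)$-connective $\Gamma$-spectrum. The limit of these fibers therefore vanishes.
\end{proof}

\section{$G$-spaces as normed coalgebras}\label{sec:recognition}

We now prove the following more precise version of Theorem~\ref{intro:rec}.

\begin{theorem}\label{thm:recognition}
Let $G$ be a finite group.
\begin{enumerate}
\item For every $G$-space $X$ and every nilpotent $G$-space $Z$, the map
\[
\Map_G(X,Z)\to\Map_{\coAlg(G)}(\Sus X,\Sus Z)
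\]
is an equivalence.
\item Every simply connected normed $G$-coalgebra is equivalent to $\Sus X$ for a simply connected $G$-space $X$.
\end{enumerate}
\end{theorem}

Conversely, $\Sus X$ is simply connected if $X$ is, by (E1). Note also that Theorem~\ref{thm:cofree} proves (1) whenever $Z=\Omega^\infty Y$ for a $1$-connective $Y$.

\subsection{The trivial group}

\begin{lemma}\label{lem:EM}
Let $F\to Z\to K$ be a fiber sequence of spaces, with $K$ pointed and simply connected. Then $\Sus F$ is the pullback of $\Sus Z\to\Sus K\leftarrow\bS$ in $\coAlg(1)$.
\end{lemma}

\begin{proof}
In a category with finite products, a square is a pullback if and only if its initial vertex is the totalization of the two-sided cobar construction on the other three. This can be checked on mapping spaces, where it is standard. By Lemmas~\ref{lem:products} and~\ref{lem:limits}, it thus suffices to show that
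\[
T_\otimes\Sus F\to\Tot\,T_\otimes\Sus(Z\times K^\bullet)
\]
is an equivalence for every $T\colon1\bto\Lambda$.

Geometric fixed points commute with the finite limits $\Tot_m$. Applying $\phi^H$ to the map into $\Tot_m$ gives $\Sus F^r\to\Tot_m\Sus(Z^r\times(K^r)^\bullet)$, where $r=|T/H|$. The $k$-th layer of this Tot-tower is $\Omega^k(\Sus Z^r\otimes(\Sigma^\infty K^r)^{\otimes k})$, which is $k$-connective. Its limit is $\Sus F^r$, by strong convergence of the Eilenberg--Moore spectral sequence over a simply connected base \cite{Dwyer}. By (E1), the fiber of the map into $\Tot_m$ is an $(m+1)$-connective $\Lambda$-spectrum, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognition} for $G=1$]
A nilpotent space $Z$ is the limit of a tower $(Z_m)$ with $Z_0=*$, in which $Z_{m+1}$ is the fiber of a map $Z_m\to K(A_m,k_m)$ with $k_m\ge2$ and $k_m\to\infty$ \cite[Theorem~3.2.2]{MP}. Statement (1) holds for the targets $K(A_m,k_m)$ by Theorem~\ref{thm:cofree}. It follows for each $Z_m$ by Lemma~\ref{lem:EM} and induction, and then for $Z$ by Lemma~\ref{lem:limits}(2).

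For (2), let $C$ be a simply connected coalgebra. We will construct a tower of simply connected spaces $(X_m)_{m\ge2}$ and compatible maps of coalgebras $g_m\colon C\to\Sus X_m$, such that the cofiber $Q_m$ of $g_m$ in spectra is $(m+1)$-connective. We begin with $X_2=*$ and the counit.

Given $g_m$, put $\pi=\pi_{m+1}Q_m$ and $K=K(\pi,m+1)$. The composite
\[
\Sus X_m\to Q_m\to\Sigma^{m+1}H\pi
\]
is adjoint to a map $X_m\to K$, and we let $X_{m+1}$ be its fiber. This space is simply connected, and $X_{m+1}\to X_m$ is $m$-connected. By Lemma~\ref{lem:EM} and Theorem~\ref{thm:cofree}, there is a fiber sequence
\[
\Map_{\coAlg(1)}(C,\Sus X_{m+1})\to\Map_{\coAlg(1)}(C,\Sus X_m)\to\Map_\Sp(C,\Sigma^{m+1}H\pi).
\]
The canonical nullhomotopy of $C\to Q_m$ therefore lifts $g_m$ to a map $g_{m+1}$.

Let $R$ be the cofiber of $\Sus X_{m+1}\to\Sus X_m$, so that there is a cofiber sequence $Q_{m+1}\to Q_m\to R$. Consider the maps
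\[
R\to\Sigma^\infty K\to\Sigma^{m+1}H\pi .
\]
The groups $\widetilde H_s(K;H_tX_{m+1})$ vanish for $s\le m$ and for $t=1$. By the relative Serre spectral sequence, the first map is thus bijective on homology in degrees $\le m+2$ and surjective in degree $m+3$. Hence it is bijective on $\pi_{\le m+2}$. So is the second map, by the Freudenthal suspension theorem and $m\ge2$.

By the choice of $g_{m+1}$, the composite $Q_m\to R\to\Sigma^{m+1}H\pi$ is the truncation map. It follows that $Q_m\to R$ is bijective on $\pi_{\le m+1}$ and surjective onto $\pi_{m+2}R=0$. Therefore $Q_{m+1}$ is $(m+2)$-connective, which completes the construction.

The space $X=\lim X_m$ is simply connected, and $\Sus X=\lim\Sus X_m$ in $\coAlg(1)$ by Lemma~\ref{lem:limits}(2). The induced map $C\to\Sus X$ is an equivalence on underlying spectra, hence an equivalence.
\end{proof}

\subsection{The general case}
Let $\mathcal E\subset(\Sp_G)_{/\bS}$ be the full subcategory of maps $E\to\bS$ with $1$-connective fiber. Call a coalgebra \emph{connected} if its counit lies in $\mathcal E$. For $E\in\mathcal E$, let $\Omega^\infty_1E$ be the fiber of $\Omega^\infty E\to\Omega^\infty\bS$ over $1$. Then $\Sus\dashv\Omega^\infty_1$ is an adjunction between $\mathcal E$ and the $G$-spaces with connected fixed points.

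Every object of $\mathcal E$ admits a section, so it has the form $\bS\oplus Y$ for a $1$-connective $Y$, and then $\Omega^\infty_1E\simeq\Omega^\infty Y$. Theorem~\ref{thm:cofree} therefore says that $\Sus\Omega^\infty_1$ is right adjoint to the forgetful functor from connected coalgebras to $\mathcal E$.

We also use the functors $\phi^H\colon\coAlg(G)\to\coAlg(1)$ induced by the bisets $G/H$. By naturality, they lift the geometric fixed point functors and satisfy $\phi^H\Sus X\simeq\Sus X^H$.

\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
For (1), consider the canonical resolution
\[
Z\to Z^\bullet=(\Omega^\infty_1\Sus)^{\bullet+1}Z .
\]
It becomes split in $\Sp_G$ after applying $\Sus$. By Lemma~\ref{lem:limits}(1), we have $\Sus Z=\Tot\,\Sus Z^\bullet$ in $\coAlg(G)$ and $\Sus Z^H=\Tot\,\Sus(Z^\bullet)^H$ in $\coAlg(1)$. The spaces $Z^H$ and $(Z^k)^H$ are nilpotent. Mapping $\bS$ into the second limit and using the case of the trivial group, we find $Z^H=\Tot(Z^\bullet)^H$. Thus $Z=\Tot\,Z^\bullet$. Statement (1) holds for each target $Z^k$ by Theorem~\ref{thm:cofree}, so it holds for $Z$ by passing to the limit.

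For (2), let $C$ be simply connected. Its canonical resolution by cofree coalgebras has terms $(\Sus\Omega^\infty_1)^{k+1}C$, which are suspension coalgebras of simply connected $G$-spaces. By (1), the resolution has the form $C\to\Sus Z^\bullet$ for a cosimplicial simply connected $G$-space $Z^\bullet$. It is split on underlying $G$-spectra, so $C=\Tot\,\Sus Z^\bullet$ and $\phi^HC=\Tot\,\Sus(Z^\bullet)^H$ as coalgebras. Put $X=\Tot\,Z^\bullet$, and let $g\colon\Sus X\to C$ be the induced map.

By the case of the trivial group, $\phi^HC\simeq\Sus X_H$ for a simply connected space $X_H$. Full faithfulness then shows that $X_H=\Tot(Z^\bullet)^H$. Hence $X^H$ is simply connected, and $\phi^Hg$ is induced by a map $X^H\to X_H$ compatible with the two limit cones over $(Z^\bullet)^H$. This map is an equivalence for every $H$, so $g$ is an equivalence by (E1).
\end{proof}

\subsection{Arbitrary $G$-spaces and ultra-commutative ring spectra}
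For a $G$-space $B$ we define $\coAlg(B)=\lim_{G/H\to B}\coAlg(H)$, where the limit is formed along the restriction functors. An object of it is \emph{simply connected} if all its components are.

\begin{corollary}\label{cor:relative}
The simply connected objects of $\coAlg(B)$ are equivalent to the $G$-spaces $X\to B$ for which all maps $X^H\to B^H$ have simply connected fibers. In particular, an arbitrary $G$-space is the same as a $1$-truncated $G$-space $B$ together with a simply connected object of $\coAlg(B)$.
\end{corollary}

\begin{proof}
By descent, $(\Spc_G)_{/B}=\lim_{G/H\to B}\Spc_H$, and the condition on $X\to B$ says that each fiber is a simply connected $H$-space. The equivalences of Theorem~\ref{thm:recognition} commute with restriction, so we may pass to the limit. For the last statement, note that a map to a $1$-truncated space has simply connected fibers if and only if it is a $1$-truncation.
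\end{proof}

Dually to Definition~\ref{def:coalg}, a \emph{biset algebra} for $G$ is an object of $\Nat(\Bis(G,-),\ul\Sp)$.

\begin{corollary}\label{cor:algebras}
The functor $X\mapsto\bS^X$ is a contravariant equivalence between
\begin{enumerate}
\item simply connected $G$-spaces whose suspension spectrum is dualizable, and
\item biset algebras $R$ for $G$ such that the cofiber of the unit $\bS\to R$ is dualizable, with $2$-connective dual.
\end{enumerate}
For $G=1$, the spaces in (1) are precisely the simply connected finite complexes.
\end{corollary}

\begin{proof}
All functors $U_\otimes$ are symmetric monoidal. Duality is therefore a natural equivalence between the functor of dualizable objects in $\ul\Sp$ and its opposite, and it exchanges dualizable coalgebras with dualizable algebras. Now apply Theorem~\ref{thm:recognition}. For the last claim, a simply connected space with finitely generated total homology is equivalent to a finite complex.
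\end{proof}

\begin{remark}\label{rk:ucom}
Let $G=1$, and restrict along the functor to $\B$ from the category of spans of finite groupoids with faithful forward leg. Then $\Bis(1,-)$ becomes the normed global category of finite sets under disjoint union. By \cite[\S2.3, \S4.1, \S6.2]{LLP}, normed functors from it to $\ul\Sp$ are the same as ultra-commutative global ring spectra whose underlying global spectrum is left induced from $\Sp$. A biset algebra is thus such an ultra-commutative ring spectrum, equipped with multiplicative deflations that coherently undo the inflations. Corollary~\ref{cor:algebras} says that, on a finite spectrum with the cohomological connectivity of a simply connected space, this structure is exactly a presentation as the Spanier--Whitehead dual of a simply connected finite complex.
\end{remark}

\begin{thebibliography}{AMGR}

\bibitem[AK]{AK} S.~Ahearn and N.~Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr.\ Geom.\ Topol.\ \textbf{2} (2002).

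\bibitem[Ant]{Antieau} B.~Antieau, \emph{Spherical Witt vectors and integral models for spaces}, preprint (2023).

\bibitem[ABHS]{ABHS} G.~Arone, T.~Barthel, D.~Heard, and B.~Sanders, \emph{The spectrum of excisive functors}, arXiv:2402.04244.

\bibitem[AC]{AC} G.~Arone and M.~Ching, \emph{A classification of Taylor towers of functors of spaces and spectra}, Adv.\ Math.\ \textbf{272} (2015).

\bibitem[AMGR]{AMGR} D.~Ayala, A.~Mazel-Gee, and N.~Rozenblyum, \emph{Stratified noncommutative geometry}, Mem.\ Amer.\ Math.\ Soc.\ (2024).

\bibitem[BB]{BB} T.~Bachmann and R.~Burklund, \emph{$\mathbb E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem[BHop]{BHop} T.~Bachmann and M.~J.~Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.

\bibitem[BH]{BH} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque \textbf{425} (2021).

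\bibitem[BHK]{BHK} T.~Barthel, K.~Hilman, and N.~Konovalov, \emph{On the universality of multiexcisive functors}, arXiv:2604.02232.

\bibitem[BlH]{BlH} J.~Blomquist and J.~Harper, \emph{Higher stabilization and higher Freudenthal suspension}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{375} (2022).

\bibitem[BMY]{BMY} A.~Blumberg, M.~Mandell, and A.~Yuan, \emph{Relative cyclotomic structures and equivariant complex cobordism}, arXiv:2310.02348.

\bibitem[Bou]{Bouc} S.~Bouc, \emph{Biset functors for finite groups}, Lecture Notes in Math.\ \textbf{1990}, Springer, 2010.

\bibitem[Car]{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent.\ Math.\ \textbf{103} (1991).

\bibitem[Dot]{Dotto} E.~Dotto, \emph{Higher equivariant excision}, arXiv:1507.01909.

\bibitem[Dwy]{Dwyer} W.~G.~Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology \textbf{13} (1974).

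\bibitem[GGN]{GGN} D.~Gepner, M.~Groth, and T.~Nikolaus, \emph{Universality of multiplicative infinite loop space machines}, Algebr.\ Geom.\ Topol.\ \textbf{15} (2015).

\bibitem[Gla1]{GlasmanStrat} S.~Glasman, \emph{Stratified categories, geometric fixed points and a generalized Arone--Ching theorem}, preprint (2015).

\bibitem[Gla2]{Glasman} S.~Glasman, \emph{Goodwillie calculus and Mackey functors}, arXiv:1610.03127.

\bibitem[Goo]{Goo} T.~Goodwillie, \emph{Calculus III: Taylor series}, Geom.\ Topol.\ \textbf{7} (2003).

\bibitem[Heu]{Heuts} G.~Heuts, \emph{Goodwillie approximations to higher categories}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{272} (2021).

\bibitem[HHR]{HHR} M.~Hill, M.~Hopkins, and D.~Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann.\ of Math.\ \textbf{184} (2016).

\bibitem[Hor]{Horel} G.~Horel, \emph{Binomial rings and homotopy theory}, J.\ Reine Angew.\ Math.\ (2024).

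\bibitem[Kle]{Klein} J.~Klein, \emph{Moduli of suspension spectra}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{357} (2005).

\bibitem[Kuh]{Kuhn} N.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent.\ Math.\ \textbf{157} (2004).

\bibitem[LLP]{LLP} T.~Lenz, S.~Linskens, and P.~P\"utzst\"uck, \emph{Norms in equivariant homotopy theory}, arXiv preprint (2025).

\bibitem[LMS]{LMS} L.~G.~Lewis, J.~P.~May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math.\ \textbf{1213}, Springer, 1986.

\bibitem[Lur]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Man]{Mandell} M.~Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001).

\bibitem[MP]{MP} J.~P.~May and K.~Ponto, \emph{More concise algebraic topology}, University of Chicago Press, 2012.

\bibitem[Nik1]{NikICM} T.~Nikolaus, \emph{Frobenius homomorphisms in higher algebra}, Proc.\ Int.\ Cong.\ Math.\ 2022, Vol.~4, 2826--2854.

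\bibitem[Nik2]{Nik} T.~Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem[Yua]{Yuan} A.~Yuan, \emph{Integral models for spaces via the higher Frobenius}, J.\ Amer.\ Math.\ Soc.\ \textbf{36} (2023).

\end{thebibliography}
\end{document}
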